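\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[shortlabels]{enumitem}

\newcommand{\Top}{\mathrm{Top}}\newcommand{\OO}{\mathrm{O}}\newcommand{\G}{\mathrm{G}}
\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\BlockDiff}{\widetilde{\mathrm{Diff}}}
\newcommand{\hAut}{\mathrm{hAut}}\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Map}{\mathrm{Map}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Sect}{\mathrm{Sect}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\fib}{\mathrm{fib}}
\newcommand{\Path}{\mathrm{Path}}\newcommand{\oC}{\mathrm{C}}
\newcommand{\R}{\mathbf{R}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\Q}{\mathbf{Q}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\RP}{\mathbf{R}P}
\newcommand{\Bt}{\mathsf{Bt}}\newcommand{\Bo}{\mathsf{Bo}}\newcommand{\Bg}{\mathsf{Bg}}
\newcommand{\tO}{\mathsf{t/o}}\newcommand{\gO}{\mathsf{g_2/o}}
\newcommand{\fE}{\mathsf{E}}\newcommand{\fZ}{\mathsf{Z}}
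\newcommand{\cH}{\mathcal{H}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{bigthm}{Theorem}\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{dfn}[thm]{Definition}\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The second Weiss derivative of BTop(--) and the theta graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the second derivative of $B\Top(-)$ in Weiss' orthogonal calculus integrally, as an $\OO(2)$-spectrum. It is induced from a sphere along the action of the symmetry group of the theta graph on its first homology. In particular it has only two cells, and the second derivative of $\Top(-)/\OO(-)$ is a sphere. We also express the failure of stability for concordances of a $2n$-dimensional disc, in degrees up to about $3n$, in terms of a stunted projective space.
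\end{abstract}

\maketitle

\section{Introduction}

\subsection{Beyond the concordance stable range}
Let $\Top(d)$ be the group of homeomorphisms of $\R^d$. For $d\neq4$ the quotient $\Top(d)/\OO(d)$ governs the passage from topological to smooth families of $d$-manifolds, and its $d$-fold loop space is $B\Diff_\partial(D^d)$, up to components. Orthogonal calculus \cite{Wei95} organises the dependence of these spaces on $d$. It approximates the functor $\Bt(V)=B\Top(V)$ by a tower of functors $T_k\Bt$ with layers
\[\Omega^\infty\big((S^{\R^k\otimes V}\wedge\Theta\Bt^{(k)})_{h\OO(k)}\big),\]
for certain spectra $\Theta\Bt^{(k)}$ with $\OO(k)$-action, the \emph{derivatives}. The same applies to $\Bo=B\OO(-)$, to $\tO=\Top(-)/\OO(-)$, and to $\Bg=B\G(-)$, where $\G(V)$ is the monoid of homotopy automorphisms of the unit sphere $S(V)$.

The bottom of the tower consists of the two classical theories of high-dimensional manifolds. The zeroth stage is $B\Top$, which is described by surgery theory. The first derivative is Waldhausen's $A(*)=K(\bS)$, which describes stable concordances \cite{Wal82,WJR13}. The second derivative is the first object that neither theory sees. The purpose of this work is to determine it.

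\subsection{The second derivative}
For $\Bo$ one has $\Theta\Bo^{(2)}\simeq\bS^{-1}$ \cite{Wei95,Aro02}, and Reis--Weiss \cite{ReW16} computed $\Theta\Bg^{(2)}$ rationally. Following work of Watanabe \cite{Wat09}, Weiss \cite{Wei21}, and Kupers--Randal-Williams \cite{KuRW} on unstable classes for discs, Krannich and Randal-Williams \cite[Theorem D]{KRW} proved that there is a rational equivalence
\[\Theta\Bt^{(2)}\simeq_\Q\Map(S^1_+,\bS^{-1}).\]
More recent calculations beyond the concordance stable range, such as \cite{BW26,LFM26}, are also rational. They leave open whether the second derivative has torsion as intricate as that of the first. We show that it does not.

Let $\theta$ be the graph with two vertices joined by three edges, and let $\Gamma=\Sigma_3\times C_2$ be its automorphism group. The action on $H_1(\theta;\R)$ embeds $\Gamma$ in $\OO(2)$ as the symmetry group of a hexagon. Let $\varrho$ be the reduced permutation representation of $\Gamma$ on the set of edges. It is $2$-dimensional, and $C_2$ acts trivially on it.

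\begin{bigthm}\label{thm:A}
There is an equivalence of $\OO(2)$-spectra
\[\Theta\Bt^{(2)}\simeq\OO(2)_+\wedge_\Gamma\bS^{-\varrho}.\]
The underlying spectrum is $\bS^{-2}\vee\bS^{-1}$, and that of $\Theta(\tO)^{(2)}$ is $\bS^{-3}$.
\end{bigthm}

The second layer of $B\Top(d)$ is thus the infinite loop space of the Thom spectrum of $d\cdot H_1(\theta;\R)-\varrho$ over $B\Gamma$.

\begin{rem}
The equivalence has a geometric source. Homeomorphisms of $V$ act on the ordered configuration space $\Conf_2(V)\simeq S(V)$ and commute with the exchange of the two points. This gives a map from $\Top(V)$ to the monoid $\G_2(V)$ of \emph{odd} homotopy automorphisms of $S(V)$. We prove that it induces an equivalence on second derivatives. The map to $\G(V)$ used in \cite{KRW} does so only after inverting $2$. The idea that higher derivatives should be related to graphs, and be detected on configuration spaces, is put forward in a rational form in \cite{RW22}.
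\end{rem}

\subsection{Concordances of discs}
Write $\oC(M)$ for the group of concordances of a compact smooth manifold. Put $\cH(M)=B\oC(M)$ and $\cH^\infty(M)=\operatorname{hocolim}_k\cH(M\times I^k)$, and let
\[\Psi_d=\fib\big(\cH(D^d)\to\cH^\infty(D^d)\big).\]
Igusa \cite{Igu88} showed that $\Psi_d$ is roughly $d/3$-connected. Krannich \cite{Kra22} obtained information in degrees up to about $d$ for even $d$, rationally and at large primes, and \cite{KRW} computes $\pi_*(\Psi_d)\otimes\Q$ in degrees up to about $\frac32d$. We find the homotopy type in this range. Let $\RP^\infty_k=\RP^\infty/\RP^{k-1}$, regarded as a spectrum.

\begin{bigthm}\label{thm:B}
There are a constant $c$ and maps, compatible with stabilisation,
\[\Psi_d\lra\Omega^\infty\Sigma^{-2}\RP^\infty_{d-1},\]
which are $(\frac32d-c)$-connected if $d$ is even, and are so after inverting $2$ if $d$ is odd.
\end{bigthm}

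For $k<3n-c$ we therefore have
\[\pi_k\big(\oC(D^\infty),\oC(D^{2n})\big)\cong\pi_{k+2}^s(\RP^\infty_{2n-1}),\qquad
\pi_k\big(\oC(D^{2n+2}),\oC(D^{2n})\big)\cong\pi_{k-2n+3}(\bS/2).\]
After inverting $2$, the group $\pi_k(\oC(D^{d+1}),\oC(D^d))$ is the stable stem $\pi^s_{k-d+3}$ for all $d$ and $k<\frac32d-c$. This is an analogue for concordances of the metastable EHP sequence.

\subsection{The homotopy type of $B\Top(d)$ away from $2$}
At odd primes, the difference between $B\Top(d)$ and its first approximation is accounted for by spherical fibrations, in a range.

\begin{bigthm}\label{thm:C}
There is a constant $c$ such that, after inverting $2$, the square
\[\begin{tikzcd}[row sep=0.4cm]
B\Top(d)\rar\dar&B\G(d)\dar\\
T_1\Bt(\R^d)\rar&T_1\Bg(\R^d)
\end{tikzcd}\]
is $(\frac52d-c)$-cartesian.
\end{bigthm}

\begin{bigcor}\label{cor:D}
For $k<5n-c$ there is an isomorphism
\[\pi_k(B\Top(2n))[\tfrac16]\cong\pi_k(B\Top)[\tfrac16]\oplus\pi_{k-2n}(A(*))[\tfrac16]^{\OO(1)}.\]
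\end{bigcor}

\begin{rem}
We have not made $c$ explicit. We also do not prove Theorem~\ref{thm:B} at the prime $2$ for odd $d$. Theorem~\ref{thm:A} does not need this case.
\end{rem}

\subsection{Structure of the proof}
We compute the second derivative of $B\G_2(-)$ in Section~\ref{sec:G2}. The comparison with $B\Top(-)$ has three steps.
\begin{enumerate}[label=(\Roman*),leftmargin=0.9cm]
\item In Section~\ref{sec:theta} we construct an integral form of Watanabe's theta class and show that it hits the bottom cell of the second derivative of $\G_2(-)/\OO(-)$. This comes down to two independent calculations, both of which give $12$.
\item In Section~\ref{sec:handle} we compute the homology of $\Psi_{2n}$ from Botvinnik--Perlmutter's theorem on handlebodies. The key point is that the spectrum measuring double points of self-maps of a handlebody has the stable twisted homology of a single sphere.
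\item In Section~\ref{sec:odd} we treat the other parity at odd primes, using Galatius--Randal-Williams' theorem and the moduli space of framed Poincar\'e complexes.
\end{enumerate}
At the prime $2$ one parity determines the derivative, by a formal argument given in Section~\ref{sec:end}.

The use of these two stable moduli spaces, and of a reflection to separate $K$-theory from the rest, comes from \cite{Kra22,KuRW,KRW}. Those works rely on the representation theory of arithmetic groups. We replace it with twisted homology over the sphere spectrum, set up in Section~\ref{sec:twisted}. We use several results of \cite{KRW} as input.

\begin{conv}
All fibres, limits and colimits are derived, and $\sigma$ is the sign representation of $C_2=\OO(1)$. The letter $c$ denotes a constant, independent of all dimensions, genera and primes, which may grow from line to line. In particular dimensions may be assumed to be large. Two objects \emph{agree below degree $k$} if their Postnikov truncations $\tau_{<k}$ are equivalent. We write $Q=\Omega^\infty\Sigma^\infty$.
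\end{conv}

\section{Two-point configurations}\label{sec:G2}

\subsection{Recollections on orthogonal calculus}
For an orthogonal functor $\fE$ write $\fE(d)=\fE(\R^d)$ and
\[\fE^{(1)}(d)=\fib\big(\fE(d)\to\fE(d+1)\big),\qquad\fE^{(2)}(d)=\fib\big(\fE^{(1)}(d)\to\Omega\fE^{(1)}(d+1)\big).\]
Then $\fE^{(2)}(d)$ is the $2d$th space of $\Theta=\Theta\fE^{(2)}$. Put $R_\fE=\fib(\fE\to T_1\fE)$. The map from $R_\fE$ to the second layer gives a diagram
\begin{equation}\label{eq:layers}
\begin{tikzcd}[row sep=0.4cm,column sep=0.4cm]
\fE^{(2)}(d)\rar\dar&R^{(1)}_\fE(d)\rar\dar&R_\fE(d)\dar\\
\Omega^\infty(S^{2d}\wedge\Theta)\rar&\Omega^\infty(S^{d+d\sigma}\wedge\Theta)_{h\OO(1)}\rar&\Omega^\infty(S^{d\cdot\R^2}\wedge\Theta)_{h\OO(2)}.
\end{tikzcd}
\end{equation}
If $\fE(d)\to T_2\fE(d)$ is $(3d-c)$-connected for all $d$, then so are the vertical maps. This is the case for $\Bo$.

For $d\ge6$ the space $(\tO)^{(1)}(d)$ is $(d+1)$-connected, and smoothing theory gives equivalences $\cH(D^d)\simeq\Omega^d(\tO)^{(1)}(d)$ compatible with stabilisation \cite[Theorem A]{BL77}. Hence
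\begin{equation}\label{eq:smoothing}
\Psi_d\simeq\Omega^dR^{(1)}_{\tO}(d),\qquad\fib\big(\cH(D^d)\to\cH(D^{d+1})\big)\simeq\Omega^d(\tO)^{(2)}(d).
\end{equation}

\subsection{Odd maps of spheres}
Let $\G_2(V)$ be the monoid of self-maps $f$ of $V\times V$ which commute with the flip, satisfy $f^{-1}(\Delta)=\Delta$ for the diagonal $\Delta$, and restrict to an equivalence of $\Conf_2(V)$. Taking products with identity maps makes $\Bg_2=B\G_2(-)$ and $\gO=\G_2(-)/\OO(-)$ into orthogonal functors, and the diagonal action gives a map $\Bt\to\Bg_2$.

In the coordinates $(x+y,x-y)$, the first component of $f$ and the length of the second range over convex sets. So $\G_2(V)$ is equivalent to the monoid of odd homotopy automorphisms of $S(V)$, stabilised by joins. Forgetting the flip gives a map $\Bg_2\to\Bg$.

\begin{thm}\label{thm:G2}\
\begin{enumerate}[(i)]
\item The map $\Bg_2(d)\to T_2\Bg_2(d)$ is $(3d-c)$-connected, and likewise for $\Bg$. The map $\Theta\Bg_2^{(2)}\to\Theta\Bg^{(2)}$ is an equivalence after inverting $2$.
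\item $\Theta\Bg_2^{(2)}\simeq\OO(2)_+\wedge_\Gamma\bS^{-\varrho}$ as $\OO(2)$-spectra.
\item $\Theta(\gO)^{(2)}\simeq\bS^{-2-\sigma}$ as $\OO(1)$-spectra.
\end{enumerate}
\end{thm}

\begin{proof}
An odd self-map of $S(V)$ is a section of a bundle over $\RP(V)$ with fibre $S(V)$, pointed by the identity map. Apply the Goodwillie tower of the identity fibrewise. Its layers are $D_m(Y)=(\partial_m\wedge Y^{\wedge m})_{h\Sigma_m}$, where $\partial_m$ is a wedge of $(1-m)$-spheres. We have $\partial_2=\bS^{-1}$, and by \cite{AM99} there is a $\Sigma_3$-equivariant cofibre sequence
\begin{equation}\label{eq:d3}
\bS\lra\Sigma^\infty_+(\Sigma_3/\Sigma_2)\lra\Sigma^2\partial_3.
\end{equation}

Let $\rho_m=1+\bar\rho_m$ be the permutation representation of $\Sigma_m$, and write $\sigma V=\sigma\otimes V$. For any base point, the suspension spectrum of $S(V)$ is canonically $\Sigma^{-1}S^V$. Moreover $\Sigma S(V)_+\simeq S^V/S^0$, and $S(\sigma V)$ is a finite free $C_2$-complex. So the $m$th layer of the section space is the infinite loop space of
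\[\big(\partial_m\wedge S^{-\bar\rho_m}\wedge\Map(S^{\sigma V}/S^0,\bS^{\rho_m\otimes\sigma V})\big)_{h(\Sigma_m\times C_2)}.\]
Unreduced suspension turns the join with $S(U)$ into the smash product with $S^U$. The structure map for $V\subset V\oplus U$ is therefore given by smashing with the diagonal $S^U\to S^{\rho_m\otimes U}$. Thus, as an orthogonal functor, the $m$th layer is the fibre of
\begin{equation}\label{eq:mlayer}
(\partial_m\wedge S^{\bar\rho_m\otimes\sigma V-\bar\rho_m})_{h(\Sigma_m\times C_2)}\lra(\partial_m\wedge S^{\rho_m\otimes\sigma V-\bar\rho_m})_{h(\Sigma_m\times C_2)}.
\end{equation}
The two terms are homogeneous of degrees $m-1$ and $m$, and the fibre is $(m-1)(d-2)$-connective. This proves the first claim. Omitting $C_2$ gives the same for $\Bg$.

Let $\Gamma'=\Sigma_2\times C_2\subset\Gamma$, and write $\Ind_\Gamma=\OO(2)_+\wedge_\Gamma(-)$. We have $\bar\rho_3=\varrho$ and $\bar\rho_3\otimes\sigma=H_1(\theta;\R)$, and $\bar\rho_3$ restricts to $\rho_2$. Collecting the terms of degree $2$ for $m=3$ and $m=2$, and delooping, we obtain a cofibre sequence
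\[\Theta\Bg_2^{(2)}\lra\Ind_{\Gamma'}\bS^{-\varrho}\overset{\kappa}\lra M=\Ind_\Gamma(\Sigma^2\partial_3\wedge\bS^{-\varrho}).\]
The space $\OO(2)/\Gamma$ is a circle, and the monodromy around it acts on $H_0(\Sigma^2\partial_3)\cong\Z[e^{2\pi i/3}]$ by a primitive cube root of unity. Hence the underlying spectrum of $M$ is $\bS^{-2}/3$. For $\Bg$ there is the same sequence with $\Sigma_2\subset\Sigma_3$ in place of $\Gamma'\subset\Gamma$. The map between the two sequences consists of transfers for double covers of circles, and these are equivalences after inverting $2$. This finishes (i).

The order of $\Gamma'$ is prime to $3$, so the equivariant homotopy class of $\kappa$ is determined by the induced map $\Z\to\Z/3$ on $\pi_{-2}$. By Haefliger \cite{Hae66}, the map $\OO(d+1)/\OO(d)\to\G(d+1)/\G(d)$ is $(2d-3)$-connected. Therefore the fibre of $\bS^{-1}=\Theta\Bo^{(2)}\to\Theta\Bg^{(2)}$ is $(-3)$-connective, and $\pi_{-3}\Theta\Bg^{(2)}=0$. By (i), this forces $\kappa\neq0$. The map $\Ind_{\Gamma'}\bS^{-\varrho}\to M$ induced by \eqref{eq:d3} is nonzero too, so it equals $\pm\kappa$. Its fibre is $\Ind_\Gamma\bS^{-\varrho}$, which proves (ii).

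Evaluation at the last basis vector is a retraction $\G_2(d+1)/\G_2(d)\to S^d=\OO(d+1)/\OO(d)$ that commutes with the maps $\fE^{(1)}(d)\to\Omega\fE^{(1)}(d+1)$. So $\bS^{-1}\to\Theta\Bg_2^{(2)}$ is injective on homology with any coefficients. The target has cells in dimensions $-2$ and $-1$ only. Choosing $\OO(1)=\Sigma_2\subset\Gamma$, we see that $\bS^{-1-\sigma}=\bS^{-\varrho}\to\Ind_\Gamma\bS^{-\varrho}$ induces an $\OO(1)$-equivariant equivalence to the cofibre $\Sigma\Theta(\gO)^{(2)}$.
\end{proof}

By (iii), \eqref{eq:layers} and \eqref{eq:smoothing}, the map $\tO\to\gO$ induces maps
\[f_d\colon\Psi_d\lra\Omega^\infty(S^{d\sigma}\wedge\bS^{-2-\sigma})_{h\OO(1)}=\Omega^\infty\Sigma^{-2}\RP^\infty_{d-1}.\]
These are the maps of Theorem~\ref{thm:B}. We measure their failure to be equivalences by the orthogonal functor
\[\fZ=\fib(R_{\tO}\to R_{\gO}).\]

\subsection{Detecting the bottom cell}\label{sec:xi}
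Let $d=2m+1$. We recall two facts from \cite[Appendix B]{KRW} about the class $E\in H^{4m}(B\mathrm{SG}(d);\Q)$ which restricts to $p_m$ on $B\mathrm{SO}(d)$.
\begin{enumerate}[(a)]
\item On an $S^{2m}$-fibration over $S^{4m}$, the value of $E/4$ is the integral of the cube of the class extending the generator of $H^{2m}(S^{2m})$. Up to sign, this is the Hopf invariant of the image under $\pi_{4m}B\G(d)\to\pi_{4m-1}S^{2m}$.
\item On framed $D^d$-bundles, the looping of $E/4$ is Kontsevich's class $\zeta_2$.
\end{enumerate}
The class $(E-p_m)/4$ is the transgression of a unique class $\xi$ of degree $4m-1$ on the fibre of $B\mathrm{SO}(d)\to B\mathrm{STop}\times B\mathrm{SG}(d)$. It pulls back to $\Top(d)/\OO(d)$ and to $R_{\gO}(d)$, and the two pullbacks agree on $R_{\tO}(d)$.

\begin{lem}\label{lem:twelve}
For large $d=2m+1$, the class $\xi$ takes the value $\pm12$ on a generator of $\pi_{2d-3}R_{\gO}(d)\cong\pi_{-3}\Theta(\gO)^{(2)}\cong\Z$.
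\end{lem}

\begin{proof}
A reflection acts on $S^{d\cdot\R^2}\wedge\bS^{-2-\sigma}$ with degree $1$, which gives the isomorphism. The generator comes from a generator $x$ of
\[\pi_{2d-2}R_{\Bg_2}(d)=\pi_{2d-2}(S^{d\cdot\R^2-\varrho})_{h\Gamma}.\]
On $x$ the Pontryagin class does not contribute. By (a) we have to compute the Hopf invariant of the image of $x$ under evaluation $\G_2(d)\to S^{2m}$.

Evaluation is compatible with Goodwillie towers. The class $x$ is trivial in the first layer. It maps to the second layer through the right-hand term of \eqref{eq:mlayer} for $m=2$, which corresponds to constant sections. It does so by the transfer for $\Gamma'\subset\Gamma$, of degree $3$. Evaluation takes this term to $D_2(S^{2m})$ by the transfer for $\Sigma_2\subset\Gamma'$, of degree $2$. Finally, the bottom class of $D_2(S^{2m})$ gives the Whitehead square, which has Hopf invariant $\pm2$.
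\end{proof}

\section{The theta class}\label{sec:theta}
This section gives the lower bound on the second derivative.

\begin{thm}\label{thm:theta}
For all large $d$, the map $\pi_{2d-3}(\tO)^{(2)}(d)\to\pi_{-3}\Theta(\gO)^{(2)}\cong\Z$ is surjective.
\end{thm}

Using the structure maps of the derivative, it suffices to prove this for one $d$. We take $d=2m+1$ with $m$ large and odd. The family below is a version of Watanabe's \cite{Wat09}. Lifting such families to concordances is an idea of Botvinnik--Watanabe \cite{BW23}, and our evaluation follows the method of Kuperberg--Thurston \cite{KT99}. We give the details because we cannot afford to pass to a multiple.

\subsection{A Borromean family}
A \emph{framed embedding} between framed $d$-manifolds is an embedding together with a homotopy between the two framings on its source. Take a $d$-ball containing three disjoint standard $m$-discs $\ell_1,\ell_2,\ell_3$, thickened to codimension $0$. Let $N$ be their complement, and let $N_{23}\simeq S^m\vee S^m$ be the complement of $\ell_2\cup\ell_3$.

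\begin{lem}\label{lem:borromean}
There is a based $S^{m-1}$-family $\beta$ of framed embeddings of $\ell_1$ in $N_{23}$, fixed near the boundary, such that
\begin{enumerate}[(i)]
\item the sphere $S^{2m-1}\to N_{23}$ that it sweeps out is the Whitehead product of the two meridians, and
\item it becomes trivial when either $\ell_2$ or $\ell_3$ is filled in.
\end{enumerate}
\end{lem}

\begin{proof}
The complement of a standard arc in a $d$-ball is $S^{2m-1}\times D^2$. Resolving a crossing of a thickened $m$-disc with the arc in all normal directions gives an $S^{m-1}$-family in this complement, which sweeps out $S^{2m-1}$ once. Write $N_{23}\cong W\times I$, where $W$ is $S^m\times S^m$ minus an open disc. Embed $S^{2m-1}\times D^2$ as a neighbourhood of a copy of $\partial W$, and push a finger of $\ell_1$ into it. This gives a family $\beta_0$ of embeddings satisfying (i).

For $i=2,3$, let $\epsilon_i$ be the framed self-embedding of $N_{23}$ which fills in $\ell_i$ and then shrinks the result away from $\ell_i$, fixing $\ell_1$. On homotopy groups these are commuting idempotents. The class $(1-\epsilon_2)(1-\epsilon_3)\beta_0$ still satisfies (i). It lifts to framed embeddings, since the $\epsilon_i$ act as the identity on the obstruction group $\pi_{2m-1}\mathrm{SO}(d)$. Applying $(1-\epsilon_2)(1-\epsilon_3)$ to a lift gives $\beta$.
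\end{proof}

The complements form a framed $N$-bundle over $S^{m-1}$, trivialised on the boundary. Let $\hat N$ be its total space with $S^{m-1}\times\partial N$ collapsed onto $\partial N$. It has cohomology only in degrees $0,m,2m,3m$, and it has a fundamental class in degree $3m$. For the classes $x_1,x_2,x_3\in H^m(\hat N)$ dual to the meridians,
\begin{equation}\label{eq:triple}
\textstyle\int_{\hat N}x_1x_2x_3=\pm1.
\end{equation}
Indeed, $x_1$ is dual to a Seifert chain for the moving disc in $S^{m-1}\times N_{23}$. The integral of $x_2x_3$ over this chain is the functional cup product of the sphere in (i).

\subsection{The construction}
Take three Hopf links $a_i\sqcup b_i$ of $m$-spheres in $D^d$, split from each other and with their standard normal framings. Choose disjoint balls meeting the link in three standard discs each, the first on $a_1,a_2,a_3$ and the second on $b_2,b_1,b_3$. Insert $\beta$ into both balls. This gives a family of links over $P=S^{m-1}\times S^{m-1}$, in which $a_1$ depends on the first coordinate $s$, the component $b_2$ depends on the second coordinate $t$, and the others are fixed.

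The fixed spheres $b_1,a_2,a_3\subset D^d\times\{1\}$ bound disjoint standard discs in $D^d\times I$. Remove tubular neighbourhoods of these discs, which amounts to attaching three trivial $m$-handles. Then attach $(m+1)$-handles along $a_1,b_2,b_3$. Over the base point the handles cancel, so we obtain a family of $h$-cobordisms $P\to\cH(D^d)$. As the target is a loop space, this map has a well-defined component $\vartheta\in\pi_{2m-2}\cH(D^d)$ on the top cell of $P$.

\begin{lem}\label{lem:dies}
The image of $\vartheta$ in $\pi_{2m-2}\cH(D^{d+1})$ is zero.
\end{lem}

\begin{proof}
After taking the product with an interval, we can move the attaching sphere $b_3$ to a different height from $a_1$ and $b_2$. In the second ball, $b_2$ then only has to avoid $b_1$. By Lemma~\ref{lem:borromean}(ii), the stabilised family is homotopic to one that does not depend on $t$.
\end{proof}

The upper ends of the $h$-cobordisms form a $D^d$-bundle $\Sigma\to P$, obtained by surgery on all six components. Let $N_1,N_2$ be the complements of the link in the two balls. Surgery on both components of a Hopf link gives back $D^d$ and turns the two meridians into a standard Hopf link. So over the base point, $N_1$ and $N_2$ are standardly embedded in $D^d$, and their cores have linking numbers $\pm\delta_{ij}$.

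The bundle $\Sigma$ arises from $D^d$ by replacing $N_1$ and $N_2$ with copies of the framed bundle above. This gives $\Sigma$ a framing which is \emph{local}, meaning that it is independent of $s$ outside $N_1$ and independent of $t$ outside $N_2$.

\subsection{The evaluation}

\begin{lem}\label{lem:eval}
On the framed bundle $\Sigma$, the looping of $p_m$ evaluates to $0$, and $\zeta_2$ evaluates to $\pm12$.
\end{lem}

\begin{proof}
The framing of the lower end extends over the $h$-cobordisms and induces a stable framing of $\Sigma$. For this stable framing the value of $p_m$ is that of the lower end, namely zero. It is also local, because the handles are attached along framed embeddings that vary only within the two balls. The difference between two local stable framings is a map $\Sigma\to\mathrm{SO}$ which factors through the $3m$-dimensional space obtained from $D^d$ by replacing each $N_i$ with $\hat N_i$. Since $3m<4m-1$, the difference does not affect $p_m$.

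We recall the definition of $\zeta_2$. The framing gives a Gauss map to $S^{2m}$ from the boundary of the fibrewise compactified two-point configuration space. Let $\hat C$ be the result of gluing $S^{2m}$ along this map. There is a unique class $\omega\in H^{2m}(\hat C)$ extending the generator of $H^{2m}(S^{2m})$, and $\zeta_2=\int_{\hat C}\omega^3$.

Let $Y$ be the quotient of $\hat C$ which forgets $s$ when neither point lies in the interior of $N_1$, and likewise for $t$ and $N_2$. Let $Y_0\subset Y_1,Y_2\subset Y$ be the images of the parts of $\hat C$ over the base point and over the two factors of $P$. We claim that $\omega$ extends from $Y_0$ to $Y$.

Let $U\subset\Conf_2(\R^d)$ be the set of configurations meeting the interior of $N_1$. The obstruction to extending over $Y_1$ lies in
\[H^{2m+1}(Y_1,Y_0)\cong H_c^{m+2}(U)\cong H_{3m}(U)\cong H_m(N_1).\]
For the last isomorphism, note that $U$ is the complement of the diagonal in a space equivalent to the join $N_1*N_1$. The obstruction is natural under enlarging $N_1$ inside $D^d$. As $N_1$ is standardly embedded, we may enlarge it by filling in $\ell_2$, or by filling in $\ell_3$. In both cases the framed bundle becomes trivial, and so does the obstruction. The kernels of the two maps out of $H_m(N_1)$ intersect trivially, so $\omega$ extends over $Y_1$. In the same way it extends over $Y_2$. Finally, $Y/(Y_1\cup Y_2)$ consists of two copies of $(\hat N_1/N_1)\wedge(\hat N_2/N_2)$, whose reduced cohomology starts in degree $4m$. This proves the claim.

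Since $Y_1\cup Y_2$ has dimension $5m+1<6m$, the fundamental class of $\hat C$ maps to $[\hat N_1\times\hat N_2]+[\hat N_2\times\hat N_1]$. The two terms contribute equally, as exchanging the points reverses both $\omega$ and the orientation. The class $\omega$ vanishes on $\hat N_1\times\{y\}$, because $y$ can be moved to infinity in the complement of $N_1$. Similarly it vanishes on $\{x\}\times\hat N_2$. Its remaining K\"unneth component is the linking form $\sum_i\pm x_i\otimes x_i$. As $m$ is odd, the cube of this class is $\pm6\,x_1x_2x_3\otimes x_1x_2x_3$. Now use \eqref{eq:triple}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
By Lemma~\ref{lem:dies} and \eqref{eq:smoothing}, the class $\vartheta$ lifts to $\pi_{2d-3}(\tO)^{(2)}(d)$. The looping of $\xi$ is primitive, so it takes the same value on $\vartheta$ as on the family over $P$. This value is $\pm12$, by Lemma~\ref{lem:eval} and fact (b) of Section~\ref{sec:xi}. Compare with Lemma~\ref{lem:twelve}.
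\end{proof}

\section{Stable twisted homology}\label{sec:twisted}
A \emph{family} over a space $B$ is a functor from $B$ to spectra or to pointed spaces. We write $\int_BE$ for the colimit of a family of spectra, and $\otimes$ for the fibrewise smash product.

\subsection{General linear and orthogonal groups over $\bS$}
Let $X$ be the tautological family over $B\GL_g(\bS)$, shifted so that its values are $\bigvee^g\bS^n$. Put
\[X_a^b=\Hom(X^{\otimes a},X^{\otimes b}),\qquad L_g=\fib\big(B\GL_g(\bS)\to B\GL_\infty(\bS)^+\big).\]

There is a hermitian analogue. Let $\cA_g$ be the classifying space of the automorphisms of $(X,q)$, where now $X=\bigvee^{2g}\bS^n$ and $q\in\Omega^{\infty+2n}(X\otimes X)_{hC_2}$ is hyperbolic. Put $\cA_g^\flat=\fib(\cA_g\to\cA_\infty^+)$. By \cite[Theorem B]{HS}, the space $\cA_\infty^+$ is a component of the Grothendieck--Witt space of a quadratic Poincar\'e structure on finite spectra. By \cite{CDH}, there is a splitting after inverting $2$
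\begin{equation}\label{eq:GW}
\mathrm{GW}\simeq K_{hC_2}\oplus\mathrm{L},
\end{equation}
whose first summand is given by hyperbolic forms. The same holds over any connective ring spectrum with involution, and quadratic $L$-theory depends only on $\pi_0$ of the ring.

\begin{lem}\label{lem:GL}
The following hold in a range of degrees tending to infinity with $g$.
\begin{enumerate}[(i)]
\item $\int_{L_g}X_a^b\simeq0$ for $a\neq b$.
\item The $a!$ contractions give an equivalence $\int_{L_g}X_a^a\simeq\bigvee_{\Sigma_a}\bS$.
\item After inverting $2$, the contractions give an equivalence from $\int_{\cA_g^\flat}X^{\otimes2a}$ to a wedge of copies of $\bS^{2an}$, indexed by the perfect matchings of $2a$ points.
\end{enumerate}
\end{lem}

\begin{proof}
These colimits stabilise with $g$. This follows from homological stability for $\GL_g(\Z)$ and for the hyperbolic unitary groups of $\Z$, with polynomial and abelian coefficients \cite[Section 5]{RWW17}, and the Serre spectral sequence of the first Postnikov stage. So take $g=\infty$.

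For a highly connected finite spectrum $M$, the map $B\GL(\bS\oplus M)\to B\GL(\bS)$ is the family $\Omega^\infty(\Sigma M\otimes X_1^1)$. Hence
\[\textstyle\int_{L_\infty}\Sigma^\infty\Omega^\infty(\Sigma M\otimes X_1^1)\simeq\Sigma^\infty\Omega^\infty\widetilde K(\bS\oplus M).\]
The $j$th Goodwillie layer of $M\mapsto\widetilde K(\bS\oplus M)$ is $((\Sigma M)^{\otimes j})_{hC_j}$ \cite{DGM13,LM12}. Compare $a$th derivatives in the variable $\Sigma M$. On the left we get $\int X_a^a$. On the right we get one copy of $\bS$ for each partition of $a$ points into cyclically ordered blocks, so $a!$ copies. The contractions are jointly surjective on $\pi_0$, and (ii) follows.

For (i) we use an argument of Quillen. Consider the $E_\infty$-monoid of triples $(X,\phi,v)$ with $\phi\in\Omega^\infty(\Sigma M\otimes X_1^1)$ and $v\in\Omega^\infty(M'\otimes X)$, where $M'$ is also highly connected. An elementary matrix gives a monoidal equivalence
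\[(X,\phi,v)\oplus(X,\phi,v)\simeq(X,\phi,v)\oplus(X,\phi,0).\]
So setting $v=0$ is homotopic to the identity on the group completion, and forgetting $v$ is an equivalence of group completions. Taking derivatives in $M$ and $M'$ gives (i) for $b>a$. The case $b<a$ is dual.

For (iii), repeat the proof of (ii) with the ring $\bS\oplus M\oplus M$, whose involution exchanges the two copies of $M$. The relative moduli space of forms is again $\Omega^\infty(\Sigma M\otimes X_1^1)$, and $X_1^1\simeq\Sigma^{-2n}X^{\otimes2}$. By \eqref{eq:GW}, the relative Grothendieck--Witt spectrum is $\widetilde K(\bS\oplus M\oplus M)_{hC_2}$. Its $j$th derivative consists of $2^{j-1}(j-1)!$ spheres, since the involution permutes the $2^j(j-1)!$ spheres for $\widetilde K$ freely. Summing over partitions gives $(2a-1)!!$ spheres, because $\exp(\sum_j2^{j-1}x^j/j)=(1-2x)^{-1/2}$. This is the number of matchings.
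\end{proof}

\subsection{Types}
We need a way to recognise families whose colimit is negligible.

\begin{dfn}
A family of spectra has \emph{type $\geq(j,k)$} if, for every $m$, it can be built by colimits and extensions from $m$-connective families and finitely many families $\Sigma^iX_a^b$ with
\[i+2(b-a)\geq j\quad\text{and}\quad i+n(b-a)\geq k.\]
The finite list is required to be independent of $g$. We then also say that the family has \emph{level $\geq j$}. The type of a family of pointed spaces is that of its suspension spectrum. A space $B$ over $B\GL_g(\bS)$ is \emph{tame} if $\int_BE$ is $j$-connective whenever $E$ has level $\geq j$.
\end{dfn}

A family of type $\geq(j,k)$ is $k$-connective. Types add under $\otimes$, and suspension adds $(1,1)$. The family $X$ has type $\ge(2,n)$, and its dual has type $\ge(-2,-n)$.

\begin{conv}
For fixed $n$, each argument below involves finitely many degrees and finitely many $X_a^b$. We take $g$ large compared to these, and understand tameness and acyclicity in this sense. Thus $L_g$ is tame and acyclic by Lemma~\ref{lem:GL}.
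\end{conv}

\begin{lem}\label{lem:types}
Let $j\ge0$ and $k\ge1$.
\begin{enumerate}[(i)]
\item If $E$ has type $\geq(j,k)$, then so does $\Omega^\infty E$, and the fibre of $\Sigma^\infty\Omega^\infty E\to E$ has level $\geq2j$.
\item Let $F'\to F\to F''$ be a fibre sequence of connected pointed families. If $F'$ and $\Sigma\Omega F''$ have type $\geq(j,k)$, then so does $F$.
\item Suppose that $j\geq1$ and $k\geq2$. If $F$ is the limit of a tower whose layers $\Omega^\infty E_i$ are increasingly connected, with each $E_i$ of type $\geq(j,k)$, then $F$ has type $\geq(j,k)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), the Goodwillie tower of $\Sigma^\infty\Omega^\infty E$ converges and has layers $(E^{\otimes i})_{h\Sigma_i}$. For (ii), write $F=F'_{h\Omega F''}$. The skeletal filtration of the bar construction has quotients $F'_+\wedge(\Sigma\Omega F'')^{\wedge i}$. Part (iii) follows from (i) and (ii) by induction.
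\end{proof}

Let $B'\to B$ be a map with connected fibres. They form a pointed family $F$ over $B'$. Over $B$ they are unpointed, but $\widetilde F=\fib(\Sigma^\infty_+F\to\bS)$ is defined there and pulls back to $\Sigma^\infty F$. For a family $E$ over $B$ there is a cofibre sequence
\begin{equation}\label{eq:compare}
\textstyle\int_BE\otimes\widetilde F\lra\int_{B'}E\lra\int_BE.
\end{equation}
Suppose $E$ is bounded below. Applying \eqref{eq:compare} to each $E\otimes\widetilde F^{\otimes i}$ gives a convergent filtration of its left-hand term, with quotients
\begin{equation}\label{eq:filtration}
\textstyle\Sigma^{i-1}\int_{B'}E\otimes(\Sigma^\infty F)^{\otimes i},\qquad i\geq1.
\end{equation}

\begin{lem}\label{lem:tame}
Suppose that $B$ is tame and that $F$ has type $\geq(j,1)$ with $j\geq1$. Then $B'$ is tame. If $E$ has level $\geq l$, then the fibre of $\int_{B'}E\to\int_BE$ is $(l+j)$-connective, and it agrees with $\int_{B'}E\otimes\Sigma^\infty F$ below degree $l+2j$.
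\end{lem}

\begin{proof}
Fix $l$. We show by downward induction on $k$ that families of type $\geq(l,k)$ over $B'$ have $l$-connective colimit. This is clear for $k\geq l$. In the induction step it suffices to treat the families $\Sigma^iX_a^b$, which come from $B$. For these, the right-hand term of \eqref{eq:compare} is $l$-connective by assumption, and the terms \eqref{eq:filtration} are $l$-connective by induction. So $B'$ is tame. The other claims now follow from \eqref{eq:filtration}.
\end{proof}

\section{Handlebodies}\label{sec:handle}
In this section we prove the even-dimensional case of Theorem~\ref{thm:B}.

\begin{thm}\label{thm:even}
The map $f_{2n}$ is $(3n-c)$-connected. Equivalently, $\fZ^{(1)}(2n)$ is $(5n-c)$-connected.
\end{thm}

\subsection{Three moduli spaces}
Put $d=2n+1$ and $N=\natural^g(S^n\times D^{n+1})$. Fix a disc $D=D^{2n}\subset\partial N$ containing the base point, and let $W$ be the complement of its interior in $\partial N$. Write $X=\Sigma^\infty N$.

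Let $\cM=B\Diff^{\mathrm{fr}}_D(N)$ be the moduli space of framed handlebodies, and let $\cM^\infty$ be its stabilisation under products with intervals. Let $\cE$ be the classifying space of the framed self-embeddings of $N$ which fix $D$ and are homotopy equivalences. The complement of such an embedding is an $h$-cobordism, so by isotopy extension the fibre of $\cM\to\cE$ is $\cH(W)$. Under stabilisation, $\cE$ becomes $B\hAut_*(N)$ by general position, and the fibre becomes $\cH^\infty(N)$.

We use the following known results.
\begin{enumerate}[label=(F\arabic*),leftmargin=1cm]
\item\label{F1} The Becker--Gottlieb transfer $\cM\to Q_0S^0$ is acyclic in a range growing with $g$. The same holds for handlebodies with a pointed map to an $n$-connected space $Y$, with target $Q_0(Y_+)$. This is \cite[Theorem A*]{BP17} together with homological stability \cite{Per18}. For stability with abelian local coefficients, see \cite{Kra19}.
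\item\label{F2} By the Dwyer--Weiss--Williams index theorem and its converse \cite{DWW03}, there is a commutative square
\[\begin{tikzcd}[row sep=0.4cm]
\cM^\infty\rar\dar&Q_0S^0\dar\\
B\hAut_*(N)\rar&B\GL_\infty(\bS)^+.
\end{tikzcd}\]
The top map is the transfer, and the right-hand map is the unit, up to sign. The map on vertical fibres restricts to an equivalence on $\cH^\infty(D)\subset\cH^\infty(N)$.
\item\label{F3} On simply connected pointed spaces $Y$, the reduced part of $\cH^\infty(Y)$ has a convergent Goodwillie tower with layers $\Omega^\infty((\Sigma^{-1}\Sigma^\infty Y)^{\otimes j})_{hC_j}$ for $j\geq2$ \cite{WJR13,Goo03}.
\item\label{F4} The map $\Psi_{2n}\to\fib(\cH(W)\to\cH^\infty(W))$ is $(3n-c)$-connected \cite[Theorem A, Corollary B]{GKK}.
\end{enumerate}
Take fibres over $Q_0S^0$ in the sequence $\cM\to\cM^\infty\times_{B\hAut_*(N)}\cE\to\cM^\infty$. Together with \ref{F2}, this gives maps
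\[B_2\lra B_1\lra B_0\lra L_g.\]
The space $B_2$ is acyclic by \ref{F1}. We study the three maps from right to left.

\subsection{Stable manifolds}

\begin{lem}\label{lem:B0}
The space $B_0$ is tame, and $\int_{B_0}X_a^b\simeq\int_{L_g}X_a^b$ for $b\geq a$. In particular $B_0$ is acyclic.
\end{lem}

\begin{proof}
The fibre $F$ of $B_0\to L_g$ sits in a fibre sequence $F'\to F\to F''$, where $F''$ is the fibre of $B\hAut_*(N)\to B\GL_g(\bS)$. The Goodwillie tower of $N$ gives a tower for $\Omega F''$ with layers $\Hom(X,D_jX)$ for $j\geq2$. By \ref{F2}, the family $\Omega F'$ is the fibre of $\cH^\infty(D)\to\cH^\infty(N)$, so it has a tower as in \ref{F3}. All these layers have type $\geq(1,n-1)$. Hence $F$ has type $\geq(2,n)$, and $B_0$ is tame by Lemma~\ref{lem:tame}.

Moreover, only families $X_a^b$ with $b>a$ occur in $\Sigma^\infty F$. Their colimits over $L_g$ vanish. The induction in the proof of Lemma~\ref{lem:tame} then shows that their colimits over $B_0$ vanish too. The case $b=a$ follows from \eqref{eq:filtration}.
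\end{proof}

\subsection{Embeddings}
Let $\Path$ be the family of path spaces over $N\times N$, with $C_2$ acting by reversal. Consider the spectrum of sections
\[\mathbf D=\Sect\big(N\times N,\,\Delta\cup(N\vee N);\,\Sigma^\infty_+\Path\big)\]
that vanish on the indicated subspace. This is a family of spectra with $C_2$-action over $B\hAut_*(N)$. The cobar construction gives a convergent tower for $\Sigma^\infty_+\Path$ whose layers $\Sigma^{-k}X^{\otimes k}$ are constant along $N\times N$. It follows that $\mathbf D$ has type $\geq(-4,-2n)$.

\begin{prop}\label{prop:B1}
The space $B_1$ is tame. If $E$ has level $\geq l$, then $\int_{B_1}E\to\int_{B_0}E$ is $(l+2n-c)$-connected. Below degree $4n-c$ we have
\[\textstyle\Sigma^\infty B_1\simeq\big(S^{d\sigma}\wedge\int_{B_0}\mathbf D\big)_{hC_2}.\]
\end{prop}

\begin{proof}
The fibrewise loop space of $B_1\to B_0$ is the fibre, over the identity, of the map from framed self-embeddings to pointed self-maps. The embedding calculus tower \cite{Wei99} converges to it by \cite{GK15}. For $r\geq2$, the $r$th layer is a space of $\Sigma_r$-equivariant sections over $\Conf_r(N)$, trivial near the fat diagonal and near configurations meeting $D$. The fibre over $(x_1,\dots,x_r)$ is the total fibre $J_r$ of the cube $S\mapsto\Conf_S(N)$.

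Equivalently, $J_r$ is the total fibre of the cube $S\mapsto N\setminus\{x_i\}_{i\in S}$ for $S\subset\{1,\dots,r-1\}$, based at $x_r$. By the framing, the suspension spectrum of each such space is an extension of $X$ by $\bigvee_S\bS^{2n}$. Apply the Goodwillie tower of the identity to this cube. The total fibres of its layers are built from the families
\[\Sigma\big((\Sigma^{-1}X)^{\otimes b}\otimes(\bS^{2n-1})^{\otimes e}\big)\quad\text{with }e\geq r-1,\]
since each of the $r-1$ spheres must occur. By Lemma~\ref{lem:types}, $J_r$ has type $\geq(u+1,u+1)$ for $u=(r-1)(2n-1)$, as a family over the space of pairs of a point of $B_1$ and a configuration.

The quotient of $N^{\wedge r}$ by the fat diagonal is stably built from the families $\Sigma^iX^{\otimes a}$ with $0\le i\leq r-a$. So taking sections adds $(-2r,-rn)$ to the type. Equivariant sections are the homotopy orbits of all sections, as $\Sigma_r$ acts freely. Now refine the $r$th layer by the Goodwillie tower of $J_r$ itself, which is $\Sigma_r$-equivariant. The resulting layers are indexed by $r\geq2$ and $j\geq1$, and have type
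\[\geq(ju+1-2r,\ ju+1-rn).\]
Except for $(r,j)=(2,1)$, this is $\geq(4n-7,n-1)$.

We split off the exceptional layer using the Euler class of Klein--Williams \cite{KW10}. Let $J$ be the family of fibres of $\Conf_2(N)\to N\times N$. The framing identifies the normal bundle of $\Delta$ with $d\sigma$, so there is an equivariant cofibre sequence over $N\times N$
\[\Sigma^\infty_+J\lra\bS\overset e\lra S^{d\sigma}\wedge\Sigma^\infty_+\Path.\]
Over $\Delta$, the section $e$ is given by constant paths and $S^0\subset S^{d\sigma}$. Over $N\vee N$ it is prescribed by pushing one point in the inward normal direction of $D$. These boundary values depend only on the pointed homotopy type of $N$. The equivariant sections with these values therefore form a fibration $B'\to B_0$. It is a torsor for $\Omega^\infty\mathbf E$, where
\[\mathbf E=(S^{d\sigma}\wedge\mathbf D)_{hC_2}\]
has type $\geq(2n-3,1)$. The section $e$ defines a lift $B_1\to B'$.

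A point of $J$ gives a nullhomotopy of $e$. Over a configuration, comparing such nullhomotopies with the tautological one is the stabilisation map $J_2\to QJ_2\simeq\Omega^\infty(S^{d\sigma-1}\wedge\Sigma^\infty_+\Path)$. So on fibrewise loop spaces over $B_0$, the map $B_1\to B'$ is the projection to the layer $(2,1)$. This projection is surjective on components, because the higher layers are highly connected. Hence the fibre of $B_1\to B'$ is connected, and it has type $\geq(4n-6,n)$. Now apply Lemma~\ref{lem:tame} to $B'\to B_0$ and to $B_1\to B'$, and use Lemma~\ref{lem:types}(i).
\end{proof}

\subsection{$h$-cobordisms}
The fibre of $B_2\to B_1$ is $\Phi=\fib(\cH(W)\to\cH^\infty(N))$. By \ref{F4}, below degree $3n-c$ there is a fibre sequence of families over $B_2$
\begin{equation}\label{eq:Phi}
\Psi_{2n}\lra\Phi\lra\fib\big(\cH^\infty(W)\to\cH^\infty(N)\big).
\end{equation}
The first family is constant, since the diffeomorphisms fix a disc in $W$ near $D$. By Poincar\'e duality, the fibre of $\Sigma^\infty W\to X$ is $\Sigma^{2n}X_1^0$. So by \ref{F3}, in this range the last family is the infinite loop space of an extension of the two families
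\begin{equation}\label{eq:Wh}
\Sigma^{2n-2}X_1^1\quad\text{and}\quad\big((\Sigma^{2n-1}X_1^0)^{\otimes2}\big)_{hC_2}.
\end{equation}

\begin{prop}\label{prop:B2}\
\begin{enumerate}[(i)]
\item The spaces $\Psi_{2n}$ and $\Phi$ are $(2n-c)$-connected.
\item Below degree $3n-c$ there is a cofibre sequence $\Sigma^\infty\Psi_{2n}\to\Sigma^{-1}\Sigma^\infty B_1\to\bS^{2n-2}$.
\item The group $H_{2n-3}(\Psi_{2n})$ has order at most $2$, and the lower reduced homology groups vanish, provided $\widetilde H_*(B_1)$ vanishes below degree $2n-1$.
\item The map $\int_{B_2}X_2^0\to\int_{B_0}X_2^0$ is $(n-c)$-connected.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The space $\Psi_{2n}$ is simply connected by \cite{Igu88}. Suppose its first nonzero reduced homology group has degree $k<2n-c$. By \eqref{eq:Phi}, this group is also $H_k(\Phi)$, with trivial monodromy. So $H_{k+1}(B_1,B_2)\neq0$. But $B_2$ is acyclic, and so is $B_1$ in this range by Proposition~\ref{prop:B1}.

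(ii) By (i), colimits over $B_2$ and over $B_1$ of a $k$-connective family agree below degree $k+2n-c$. So \eqref{eq:compare} identifies $\Sigma^{-1}\Sigma^\infty B_1$ with $\int_{B_2}\Sigma^\infty\Phi$ in our range. The sequence \eqref{eq:Phi} is in the stable range, and we take its colimit over $B_2$. The first term gives $\Sigma^\infty\Psi_{2n}$. The first family in \eqref{eq:Wh} gives $\bS^{2n-2}$, by Proposition~\ref{prop:B1} and Lemmas~\ref{lem:B0} and~\ref{lem:GL}. The second has level $\geq4n-6$, so it does not contribute.

(iii) Let $e_i,f_i$ be the standard hyperbolic basis of $H_n(W)$, with the $e_i$ trivial in $N$. By \ref{F3}, the reduced part of $\pi_{2n-2}\cH^\infty(W)$ is $H_n(W)^{\otimes2}$ modulo the relation $x\otimes y=(-1)^{n-1}y\otimes x$. The sphere $\bS^{2n-2}$ in (ii) is generated by $e_1\otimes f_1$. So under the assumption, the first possibly nonzero group is $H_{2n-3}(\Psi_{2n})=\pi_{2n-3}\Psi_{2n}$. It is generated by the image of $e_1\otimes f_1$ under the connecting map
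\[\pi_{2n-2}\cH^\infty(W)\lra\pi_{2n-3}\Psi_{2n}\]
given by \ref{F4}. This map is invariant under all of $\Diff_\partial(W)$. There is a diffeomorphism with $e_1\mapsto f_1$ and $f_1\mapsto(-1)^ne_1$, and it sends $e_1\otimes f_1$ to its negative.

(iv) By Proposition~\ref{prop:B1} we may replace $B_0$ with $B_1$. The fibre of the map then agrees with $\int_{B_2}X_2^0\otimes\Sigma^\infty\Phi$ below degree $2n-c$. By (i), \eqref{eq:Phi} and \eqref{eq:Wh}, below degree $n-c$ this family is an extension of $(-c)$-connective families of level $\geq2n-c$ which come from $B_1$. Their colimits over $B_1$, and hence over $B_2$, vanish below degree $2n-c$.
\end{proof}

\subsection{The double point calculation}
We now compute $\int_{B_0}\mathbf D$. A map of families $\phi\colon X^{\otimes k}\to X^{\otimes a}$ gives a map $\int_{B_0}X_a^k\to\bS$ by $f\mapsto\operatorname{tr}(f\phi)$. We write $\phi$ in dual form, as an operation on the dual of $X$ with $a$ inputs and $k$ outputs. Let $uv$ be the commutative product dual to the reduced diagonal of $N$, and let $w(u)$ be the trace of multiplication by $u$. Then $w$ is dual to the reduced Becker--Gottlieb transfer. The resulting classes resemble Kawazumi's classes for automorphism groups of free groups \cite{KV23}.

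\begin{lem}\label{lem:basis}
For $a=1,2$, the spectrum $\int_{B_0}X_a^k$ is trivial if $k>a$. Otherwise it agrees below degree $n-c$ with a wedge of copies of $\bS$, and the following operations form a basis of its cohomology.
\[\begin{array}{c|ccc}
&k=0&k=1&k=2\\\hline
a=1&w(u)&u&\\
a=2&w(u)w(v),\ w(uv)&w(v)u,\ w(u)v,\ uv&u\otimes v,\ v\otimes u
\end{array}\]
\end{lem}

\begin{proof}
The cases $k\geq a$ follow from Lemmas~\ref{lem:B0} and~\ref{lem:GL}.

Let $k=a-1$, and let $F$ be the fibre of $B_0\to L_g$. By \eqref{eq:compare} we have $\int_{B_0}X_a^k\simeq\int_{L_g}X_a^k\otimes\widetilde F$. Below degree $2n-c$, the space $F$ is the space of desuspensions of $X$. In this range the reduced diagonal identifies it with the space of lifts of the Tate diagonal of $X$ to $(X\otimes X)^{hC_2}$ \cite{Kle05,Heu21}. So $\widetilde F$ agrees with $(X_1^2)_{hC_2}$, in such a way that the reduced diagonal $\widetilde F\to X_1^2$ becomes the norm map. Thus below degree $n-c$ we get
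\[\textstyle\int_{B_0}X_a^k\simeq\big(\int_{L_g}X_{a+1}^{a+1}\big)_{hC_2}\simeq\big(\bigvee_{\Sigma_{a+1}}\bS\big)_{hC_2}.\]
The action on the summands is free, and the norm takes a summand to the sum over its orbit. A basis for the cohomology is therefore given by contracting with the reduced diagonal, once for each orbit. These are the listed operations.

For $(a,k)=(2,0)$ we may work over $B_2$, by Proposition~\ref{prop:B2}(iv). By \ref{F1}, the transfer gives
\[\textstyle\int_{B_2}\Sigma^\infty_+\Map_*(N,Y_1\times Y_2)\simeq\Sigma^\infty_+\big(QY_1\times QY_2\times Q(Y_1\wedge Y_2)\big).\]
Let $Y_1,Y_2$ be spheres of large dimension, and compare the parts that are linear in both. On the left we get $Y_1\wedge Y_2\wedge\int_{B_2}X_2^0$. On the right we get two copies of $Y_1\wedge Y_2$. The two projections are $w(u)w(v)$ and $w(uv)$.
\end{proof}

\begin{prop}\label{prop:D}
Below degree $n-c$ we have $\int_{B_0}\mathbf D\simeq\bS^{-1-\sigma}$, as spectra with $C_2$-action.
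\end{prop}

\begin{proof}
In the cobar tower, the $k$th layer of $\mathbf D$ is $\Sigma^{-k}\fib(X_2^k\to X_1^k)$, where the map restricts to the diagonal. So the cohomology of $\int_{B_0}\mathbf D$ is computed by the second row of the table modulo the image of the first. This image is spanned by $w(uv)$ and $uv$.

The differential is $\partial=\sum_i(-1)^id_i$, where the $d_i$ are the transposes of the cobar cofaces. The inner ones multiply adjacent outputs. The outer cofaces insert an end point of the path. Hence $d_0\phi$ is the partial trace of $z\mapsto\phi(zu,v)$ over the first output, and $d_k\phi$ is the partial trace of $z\mapsto\phi(u,vz)$ over the last output. We find
\begin{align*}
\partial(u\otimes v)&=w(u)v-uv+w(v)u,&\partial(w(v)u)&=w(u)w(v)-w(uv),\\
\partial(v\otimes u)&=uv-uv+uv,&\partial(w(u)v)&=w(uv)-w(u)w(v).
\end{align*}
Modulo $uv$ and $w(uv)$, this is a complex $\Z^2\to\Z^2\to\Z$. Its only homology is a copy of $\Z$, generated by $v\otimes u$.

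The layers with $k>2$ have trivial colimit, so the colimit of the layer $k=2$ maps equivariantly to $\int_{B_0}\mathbf D$. Reversal acts on $\Delta^2/\partial\Delta^2$ as on $S^{1+\sigma}$, and it acts on $X_2^2$ by conjugation with the flip. Both contractions $X_2^2\to\bS$ are invariant. So this colimit is $\bS^{-1-\sigma}\vee\bS^{-1-\sigma}$, and the summand dual to $v\otimes u$ maps by an equivalence in our range.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:even}}
By Propositions~\ref{prop:B1} and~\ref{prop:D}, the spectrum $\Sigma^\infty B_1$ agrees with $\Sigma^{-1}\RP^\infty_{2n}$ below degree $3n-c$. We work in this range from now on. Proposition~\ref{prop:B2} gives a cofibre sequence
\[\Sigma^\infty\Psi_{2n}\lra\Sigma^{-2}\RP^\infty_{2n}\lra\bS^{2n-2},\]
and shows that $H_{2n-3}(\Psi_{2n})$ has order at most $2$. By Theorem~\ref{thm:theta} and \eqref{eq:layers}, the map $f_{2n}$ sends this group onto $H_{2n-3}(\Sigma^{-2}\RP^\infty_{2n-1})=\Z/2$. So the second map in the sequence has degree $\pm2$ on the bottom cell. In particular, the source and target of $f_{2n}$ both become trivial after inverting $2$. Their homology is finitely generated, so it remains to consider cohomology modulo $2$.

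Both sides have one class in each degree $\geq2n-3$. Write $x^i$ for the class of degree $i-2$ in the target and $y^i$ for that in the source, where $i\geq2n-1$. Then $f_{2n}^*x^i=\varepsilon_iy^i$ with $\varepsilon_i\in\Z/2$. We know that $\varepsilon_{2n-1}=1$, and applying $\mathrm{Sq}^1$ gives $\varepsilon_{2n}=1$. For $i\geq2n$, the Steenrod squares act on the $y^i$ as they do on the $x^i$. The relations
\[\mathrm{Sq}^2x^{4j+2}=x^{4j+4}=\mathrm{Sq}^1x^{4j+3},\qquad\mathrm{Sq}^2x^{4j+3}=x^{4j+5},\qquad\mathrm{Sq}^1x^{4j+5}=x^{4j+6}\]
show that $\varepsilon_{4j+2}=\dots=\varepsilon_{4j+6}$ whenever $4j+2\geq2n$. If $n$ is odd, then all $\varepsilon_i$ equal $1$ and we are done.

If $n$ is even, we use the result for $n-1$. The map $\RP^\infty_{2n-3}\to\RP^\infty_{2n-1}$ is injective on cohomology modulo $2$. Since the $f_d$ are compatible with stabilisation, $f_{2n}^*$ is injective, and hence an isomorphism.\qed

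\section{Odd primes}\label{sec:odd}
In this section we fix an odd prime $p$, and localise spectra, homology groups and higher homotopy groups at $p$.

\begin{thm}\label{thm:odd}
The space $\fZ(d)$ is $p$-locally $(\frac52d-c)$-connected.
\end{thm}

By Theorem~\ref{thm:even} it suffices to treat $d=2n+1$. As before, $W$ is $\sharp^g(S^n\times S^n)$ minus an open disc. We now write $X=\Sigma^\infty W$.

\subsection{Framed Poincar\'e complexes}
Let $\cP_g$ be the moduli space of triples equivalent to $(W,\alpha,\nu)$. Here $W$ is regarded as a pointed space, $\alpha\colon S^{2n-1}\to W$ is the inclusion of the boundary, and $\nu$ is the stable nullhomotopy of $\alpha$ given by the standard stable framing. The pair $(\alpha,\nu)$ determines a point $q\in\Omega^{\infty+2n-1}D_2X$, which gives a map $\cP_g\to\cA_g$. Put
\[\Lambda=\fib(\cP_\infty^+\to\cA_\infty^+).\]
The next result is a $p$-local form of the two-loop part of a calculation of Berglund--Madsen \cite{BM20}.

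\begin{prop}\label{prop:Lambda}
Below degree $3n-c$, the reduced homology of $\Lambda$ vanishes, with the following exceptions. The group $H_{2n}(\Lambda)$ is torsion-free. If $p=3$, then $H_{2n+4j-1}(\Lambda)$ has order at most $3$ for $j\geq1$.
\end{prop}

\begin{proof}
Let $F$ be the fibre of $\cP_g\to\cA_g$. It is $(n-c)$-connected. The stated properties pass to sequential colimits, so it suffices to prove them for $\int_{\cA_g^\flat}\widetilde F$ with $g$ large and even. All colimits below are over $\cA_g^\flat$.

\smallskip\noindent\emph{Step 1: the even part.}
Call a $\pi_1\cA_g$-module \emph{even} or \emph{odd} if the central element $-1$ acts by $+1$ or by $-1$. The higher homotopy groups of $\cA_g$ are even, and $-1$ is trivial in $\pi_1\cA_\infty^+$ because $g$ is even. So $\cA_g$ and $\cA_g^\flat$ have no homology or cohomology with odd coefficients. Every bounded family over $\cA_g$ therefore splits naturally into an even and an odd part, and only the even part contributes to the colimit.

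Families over $\cP_g$ whose homotopy groups lie in a window of width less than $n-c$ descend uniquely to $\cA_g$. So for families over $\cP_g$ whose homotopy is odd below degree $2n-c$, the even part is defined below degree $3n-c$, and taking it is an exact operation.

For an $(n-c)$-connected pointed space $U$, let $\mathrm{Pr}(U)$ be the fibre of the diagonal $\Sigma^\infty U\to(\Sigma^\infty U\wedge U)^{hC_2}$. Since $p$ is odd, the metastable EHP sequence gives $\pi_*U\cong\pi_*\mathrm{Pr}(U)$ below degree $3n-c$. In this range, $\mathrm{Pr}$ thus preserves fibre sequences and satisfies $\mathrm{Pr}(\Omega^\infty E)\simeq E$.

Over $\cP_g$, composition with $\alpha$ gives a fibre sequence $\Omega F\to U_1\to U_2$. Here $U_1$ is the fibre of $\Map_*(W,W)\to\Map(X,X)$, with Goodwillie layers $\Hom(X,D_jX)$ for $j\geq2$. The space $U_2$ consists of the lifts of $q$ to a pair $(\alpha,\nu)$, and has layers $\Sigma^{1-2n}D_jX$ for $j\geq3$. Put
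\begin{align*}
C_1&=\Sigma\Hom(X,D_2X),&C_2&=\Sigma^{2-2n}D_3X,\\
K_1&=\Sigma\Hom(X,D_3X),&K_2&=\Sigma^{2-2n}D_4X.
\end{align*}
For the rest of this proof $C_2$ denotes this family, and the group of order two is written $\Sigma_2$. The $C_i$ are odd and $n$-connective, and the $K_i$ are even and $(2n-1)$-connective. So $\mathrm{Pr}(F)$ agrees with $C=\fib(C_1\to C_2)$ below degree $2n-c$, and its even part is $K=\fib(K_1\to K_2)$. Below degree $3n-c$ we obtain a cofibre sequence
\begin{equation}\label{eq:Lambda}
\textstyle\int K\lra\int\widetilde F\lra\big(\int C\otimes C\big)_{h\Sigma_2}.
\end{equation}

Let $H=H_n(W)$, placed in degree $n-1$, and let $\mathbf L_j=(\mathrm{Lie}(j)\otimes H^{\otimes j})_{\Sigma_j}$. On bottom homotopy groups, the maps $C_1\to C_2$ and $K_1\to K_2$ evaluate a derivation on $\alpha=\sum_i[e_i,f_i]$. So they are the bracket maps $H\otimes\mathbf L_j\to\mathbf L_{j+1}$ for $j=2,3$. These are surjective. Hence $C$ is $n$-connective and $K$ is $(2n-1)$-connective.

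\smallskip\noindent\emph{Step 2: two trivalent vertices.}
By Lemma~\ref{lem:GL}(iii), the spectrum $\int C_i\otimes C_j$ is a sum over the orbits of $\Sigma_{i+1}\times\Sigma_{j+1}$ on matchings of six points. Each summand is the homotopy orbit spectrum of the stabiliser acting on a wedge of $2n$-spheres. All stabilisers are $2$-groups, except for that of the theta graph when $i=j=2$, which is the diagonal $\Sigma_3$.

For that orbit, the coefficient module is the tensor square of $H_{-2}(\partial_3)$. By \eqref{eq:d3} this is $I\otimes I$, where $I$ is the augmentation kernel of the projective module $\Z_{(p)}[\Sigma_3/\Sigma_2]$. For $k>0$ we have $H_k(\Sigma_3;I\otimes I)\cong H_{k+2}(\Sigma_3)$. This is $\Z/3$ if $p=3$ and $k\equiv1\pmod4$, and it is zero otherwise.

The spectrum $\int C\otimes C$ is $2n$-connective, and it is the total fibre of the square formed by the $\int C_i\otimes C_j$. It follows that its homology is torsion-free in degree $2n$, and equals $H_{k+2}(\Sigma_3;I\otimes I)$ in degree $2n+k$ for $k>0$. So it has the homology described in the statement. The same holds for its retract in \eqref{eq:Lambda}.

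\smallskip\noindent\emph{Step 3: one vertex of valence four.}
The stabilisers of a matching of four points in $\Sigma_3$ and $\Sigma_4$ are $2$-groups. So $\int K_1$ and $\int K_2$ are wedges of $(2n-1)$-spheres, and by connectivity so is $\int K$. It remains to show that the torsion-free group $\pi_{2n-1}\int K$ maps trivially to $H_{2n-1}\int\widetilde F$.

This group is the group of coinvariants of $\pi_{2n-1}K$, and $\pi_{2n-1}K$ maps onto $\ker(H\otimes\mathbf L_3\to\mathbf L_4)$ with finite kernel. There is an exact sequence of lattices
\[0\lra\mathrm{Lie}(\!(4)\!)\lra\Ind_{\Sigma_3}^{\Sigma_4}\mathrm{Lie}(3)\lra\mathrm{Lie}(4)\lra0,\]
whose first term is spanned by the trivalent trees with four leaves. So the kernel is spanned by such trees with leaves labelled in $H$. By Lemma~\ref{lem:GL}(iii), $\pi_{2n-1}\int K$ is generated by the three trees with labels $e_1,f_1,e_2,f_2$, and isometries act trivially on it.

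Let $t$ be the tree in which $e_1$ is adjacent to $f_1$. Orient the other two, $t'$ and $t''$, so that the IHX relation reads $t=t'+t''$. The isometry exchanging $e_2$ and $f_2$ up to sign fixes $t$, and hence exchanges $t'$ and $t''$. So $t=2t'=2t''$ in the coinvariants, and $t$ is a generator.

By the Jacobi identity, the tripods labelled $(e_1,f_1,e_3)$ and $(f_3,e_2,f_2)$ lie in the kernel of $H\otimes\mathbf L_2\to\mathbf L_3$, so they lift to $\pi_nF$. Their Whitehead product is even, and so lies in $\pi_{2n-1}K$. Rationally it is the bracket of the corresponding derivations \cite{BM20}, which is $\pm t$. It therefore represents a generator. But Whitehead products have trivial Hurewicz image.
\end{proof}

\subsection{Surgery}

\begin{prop}\label{prop:surgery}
Let $d=2n+1$. Below degree $5n-c$, the relative homology of the map $R_{\tO}(d)\to\OO/\OO(d)$ is a summand of $\widetilde H_{*-2n}(\Lambda)$.
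\end{prop}

\begin{proof}
Let $\cN$ and $\widetilde\cN$ be the moduli spaces of stably framed $W$-bundles and $W$-block bundles, relative to the boundary, in the limit $g\to\infty$. Put
\[Y=\BlockDiff_\partial(D^{2n})/\Diff_\partial(D^{2n})\simeq\Omega^{2n}\fib\big(\tO(2n)\to\Top/\OO\big).\]
We claim that $Y\to\BlockDiff_\partial(W)/\Diff_\partial(W)$ is $p$-locally $(3n-c)$-connected. Both sides are filtered by deloopings of the spaces $\cH(-\times I^k)$ \cite{WW88}. By \cite{GKK}, the relative terms are stable below degree $3n-c$. So in this range the difference between the two sides is the homotopy orbit spectrum of an involution on the reduced part of $\cH^\infty(W)$. By \ref{F3}, this spectrum is a retract of a wedge of $p$-local $(2n-2)$-spheres. It is rationally trivial by \cite[Theorem 4.1, Proposition 4.3]{KRW}, so it is trivial.

The claim shows that the monodromy acts trivially on the homology of the fibre of $\cN\to\widetilde\cN$ in this range. By the comparison theorem for spectral sequences, $Y\to\cN^+\to\widetilde\cN^+$ is then a fibre sequence below degree $3n-c$.

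Both moduli spaces have a Pontryagin--Thom map to $\Omega^{\infty+2n}\bS$, and we pass to the fibres of these maps. By \cite{GRW17}, the space $\cN^+$ is a component of $\Omega^{2n}Q(\OO/\OO(2n)_+)$, so the first fibre is $\Omega^{2n}Q(\OO/\OO(2n))$. By surgery theory, the second is the fibre of the surgery obstruction $\cP_\infty^+\to\Omega^{\infty+2n}\mathrm{L}(\Z)$, up to components. Away from $2$, the surgery obstruction is the difference between the symmetric signatures of a framed manifold and of the Poincar\'e complex \cite{Ran92}. The first of these has been trivialised by passing to the fibre. The second factors through the projection $\cA_\infty^+\to\Omega^{\infty+2n}\mathrm{L}(\Z)$ from \eqref{eq:GW}; see \cite{RW24}. We obtain fibre sequences
\begin{equation}\label{eq:surgery}
Y\lra\Omega^{2n}Q(\OO/\OO(2n))\lra\Lambda',\qquad\Lambda\lra\Lambda'\lra\Omega^\infty(K(\bS)_{hC_2}),
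\end{equation}
the first of which is valid below degree $3n-c$. By the Alexander trick, the first map is the stabilisation of the scanning map $Y\to\Omega^{2n}(\OO/\OO(2n))$.

A reflection $r$ of $\R^{2n}$ acts on all these spaces, by changing both the framing and the parametrisation of the boundary; compare \cite[Section 6.5]{KuRW}. After looping once, the telescope of $1-r$ extracts the $(-1)$-eigenspaces of the homotopy groups and preserves fibre sequences. We identify the results, bearing in mind that $r$ reverses one of the $2n$ loop coordinates.
\begin{enumerate}[(a)]
\item The reflection negates $q$, so it acts trivially on the hyperbolic summand of \eqref{eq:GW}. Thus $\Lambda'$ contributes a retract of $\Lambda$.
\item On the homology of $\OO/\OO(2n)$, the reflection negates the Euler class and fixes the other generators. So in our range the middle term contributes $\Omega^{2n}(\OO/\OO(d))$.
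\item The reflection acts by $-1$ on the first layer of the tower of $\tO$. By Theorem~\ref{thm:even}, the map $R_{\tO}(2n)\to R_{\tO}(d)$ is $p$-locally $(5n-c)$-connected. The reflection fixes its image on homotopy groups, being homotopic in $\OO(d)$ to the reflection in the last coordinate. So $Y$ contributes $\Omega^{2n}R_{\tO}(d)$.
\end{enumerate}
All three contributions are in the stable range, and the long exact sequence in homology gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:odd}}
Let $d=2n+1$ and work below degree $5n-c$. The first layer of $\Bo(d)$ is $p$-locally trivial, so $R_{\Bo}(d)\simeq\OO/\OO(d)$. The reduced homology of this space is $\Z_{(p)}$ in each of the degrees $k_j=4n+4j-1$ with $j\geq1$, and zero otherwise.

By Theorem~\ref{thm:G2} and \eqref{eq:layers}, we have
\[\widetilde H_*(R_{\gO}(d))\cong H_{*-4n+1}(B\OO(2)),\qquad\widetilde H_*(R_{\Bg_2}(d))\cong H_{*-4n}(\Gamma).\]
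The first is $\Z_{(p)}$ in the degrees $k_j$ with $j\geq0$. So for $j\geq1$, the second map in
\[H_{k_j}(R_{\tO}(d))\lra H_{k_j}(R_{\gO}(d))\lra H_{k_j}(\OO/\OO(d))\]
is injective, with cokernel $H_{4j-1}(\Gamma)$. This cokernel is $\Z/3$ if $p=3$, and zero otherwise. By Propositions~\ref{prop:Lambda} and~\ref{prop:surgery}, the composite is injective too. Its cokernel embeds in the relative homology group of degree $k_j$, whose order is at most that of $H_{4j-1}(\Gamma)$. Hence the first map is an isomorphism and the cokernel is the whole relative group. The latter implies $H_{k_j-1}(R_{\tO}(d))=0$.

The only remaining homology group of $R_{\tO}(d)$ is in degree $k_0=2d-3$, and it is torsion-free. It maps onto $H_{k_0}(R_{\gO}(d))$ by Theorem~\ref{thm:theta}, and it has rank one by \cite[Theorems A and D]{KRW}. So $R_{\tO}(d)\to R_{\gO}(d)$ is a homology isomorphism in our range. Both spaces are simply connected, so the theorem follows.\qed

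\section{The second derivative}\label{sec:end}
We now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorem~\ref{thm:G2} it suffices to show that $\Theta=\Theta\fZ^{(2)}$ is trivial. By Theorem~\ref{thm:odd}, its $2d$th space is $(\frac52d-c)$-connected after inverting $2$. So $\Theta[\frac12]\simeq0$, and it remains to show that $\pi_*(\Theta;\Z/2)=0$.

Consider the composite of the fibre inclusion and the connecting map
\[\delta\colon\Omega^2\fZ^{(2)}(2n+1)\lra\Omega^2\fZ^{(1)}(2n+1)\lra\fZ^{(2)}(2n).\]
By Theorem~\ref{thm:even}, the spaces $\fZ^{(1)}(2n)$ and $\fZ^{(1)}(2n+2)$ are $(5n-c)$-connected, so $\delta$ is $(5n-c)$-connected. By naturality for $\fZ\to T_2\fZ$ and \eqref{eq:layers}, the map $\delta$ covers a self-map of $S^{4n}\wedge\Theta$. This self-map is the cellular boundary from dimension $2n+1$ to dimension $2n$ in $\RP^\infty$, with coefficients in $\Theta$. It is therefore $\pm(1-\tau)$, where $\tau$ generates $\OO(1)$.

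Each element of $\pi_k(\Theta;\Z/2)$ comes from $\pi_{4n+k}(\fZ^{(2)}(2n);\Z/2)$ for all large $n$. So $1-\tau$ is surjective on $\pi_*(\Theta;\Z/2)$. Since $(1+\tau)(1-\tau)=0$, we get $\tau=-1$, and hence multiplication by $2$ is surjective. These groups are annihilated by $4$, so they vanish.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:B} and~\ref{thm:C}]
Below degree $2d-c$, the fibre of $f_d$ is $\Omega^d\fZ^{(1)}(d)$. So Theorem~\ref{thm:B} follows from Theorems~\ref{thm:even} and~\ref{thm:odd}.

The loop space of the fibre of $R_{\Bt}(d)\to R_{\Bg_2}(d)$ is $\fZ(d)$. By Theorem~\ref{thm:G2}(i), the map $R_{\Bg_2}(d)\to R_{\Bg}(d)$ is $(3d-c)$-connected after inverting $2$. So Theorem~\ref{thm:C} follows from Theorem~\ref{thm:odd}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Invert $6$. The group $\Gamma$ acts on $S^{2n\cdot\R^2-\varrho}$ with nontrivial orientation character, so the homotopy orbits vanish. By Theorems~\ref{thm:C} and~\ref{thm:G2}, the map $B\Top(2n)\to T_1\Bt(2n)$ is then $(5n-c)$-connected. The fibre of $T_1\Bt(2n)\to B\Top$ has homotopy groups $\pi_{*-2n}(A(*))^{\OO(1)}$. A reflection in $\OO(2n)$ acts on these by $-1$, and it acts trivially on $\pi_*B\Top$. So the long exact sequence of homotopy groups splits.
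\end{proof}

\end{document}
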